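\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\title[]{Analyticity of the logarithmic poles of $k$-subharmonic functions on a complex manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddb}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\sq}[1]{\sqrt{-1}\partial #1\wedge\overline{\partial} #1}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\overline{\Gamma}_k}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\begin{abstract}
We prove a local analyticity theorem of Siu type for $k$-subharmonic functions with respect to an arbitrary Hermitian metric. Up to a negligible set, the upper level sets of the Lelong number are stratified by analytic sets of codimension less than $k$. As a consequence, the Dirichlet problem for the $k$-Hessian equation is solvable as soon as there is an unbounded strict subsolution with no logarithmic pole along a compact subvariety of codimension less than $k$.
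\end{abstract}

\maketitle

\section{Introduction}

The link between the complex Monge-Amp\`ere equation and algebraic geometry rests on the fact that the singularities of plurisubharmonic functions produce subvarieties. This paper establishes such a link, locally, for the $k$-Hessian equation.

Let $\sigma_j$ be the $j$-th elementary symmetric polynomial on $\mathbb{R}^n$, and let $\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$ be the G\aa rding cone \cite{Ga}. Let $(X,\alpha)$ be a Hermitian manifold of dimension $n$, with a smooth real $(1,1)$ form $\chi$. A smooth function $v$ is \emph{admissible} if the eigenvalues of $\chi+\ddb v$ with respect to $\alpha$ lie in $\G$. A function $u\in L^1_{loc}$ is \emph{$k$-subharmonic} if it is locally a decreasing limit of admissible functions. This class was introduced by B\l ocki \cite{Bl} in $\C^n$; see Gu-Nguyen \cite{GN} for its description by currents in the Hermitian case. We set
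\[
\nu(u,x)=\liminf_{y\to x}\frac{u(y)}{\log|y-x|},\qquad E_c=\{x:\nu(u,x)\geq c\}.
\]
When $k=n$, the theorem of Siu \cite{Siu} states that $E_c$ is analytic for every $c>0$.

When $k<n$, this statement fails for two reasons. First, a sum of small multiples of translates of $-|z|^{2-2n/k}$ can have $\nu=\infty$ on a dense set. Second, write $z=(z',z'')\in\C^{n-k}\times\C^k$, let $\theta>0$ be smooth, and put
\begin{equation}\label{example}
u=\theta(z')\log|z''|+|z''|^{1/2}.
\end{equation}
Near $z''=0$ the complex Hessian of $u$ is at least $C^{-1}|z''|^{-3/2}|dz''|^2-C|z''|^{-1/2}|dz'|^2$. So $u$ is $k$-subharmonic there, and $E_c=\{z''=0,\ \theta\geq c\}$ is an arbitrary closed subset of $\C^{n-k}$. Analytic structure can therefore be expected only in dimensions greater than $n-k$. The classical proofs do not apply in that range, since H\"ormander's estimate for $(0,1)$ forms and Kiselman's minimum principle both require plurisubharmonicity.

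Densities measured against the fundamental solution were studied by Harvey-Lawson \cite{HL} and Dinew-Ko\l odziej \cite{DK}, and the optimal integrability of $k$-subharmonic functions was recently obtained by Pang-Sun-Wang-Zhou \cite{PSWZ}. The work closest to ours is that of Chu-McCleerey \cite{CM}. They proved that the strength of the logarithmic pole is constant along a complex submanifold of codimension less than $k$ in a compact K\"ahler manifold. There the submanifold is given in advance. Subvarieties of the same dimensions occur in the numerical criteria conjectured by Sz\'ekelyhidi \cite{Sz} and Murakami \cite{Mu}, which were proved in a uniform version on projective manifolds by Chen-Nie-Xu \cite{CNX}, and on compact K\"ahler manifolds by Fu-Li-Zhang-Zhang \cite{FLZZ}. Those results concern cohomology classes rather than the poles of a given function.

We produce the subvarieties from the function alone, with no compactness and no K\"ahler condition. Call $E\subset X$ \emph{$p$-negligible} if $F(E\cap U)$ has Lebesgue measure zero for every holomorphic submersion $F:U\to\C^p$ on an open set $U\subset X$. An analytic set is $p$-negligible exactly when its dimension is less than $p$.

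\begin{thm}\label{thm-main}
Let $(X,\alpha)$ be a Hermitian manifold of dimension $n$, let $2\leq k\leq n$, let $u$ be $k$-subharmonic, and let $c>0$. There are closed subsets of $X$
\[
\emptyset=S_n\subset S_{n-1}\subset\dots\subset S_{n-k+1}\subset E_c
\]
such that, for $n-k+1\leq p\leq n-1$:
\begin{enumerate}
\item $S_p\setminus S_{p+1}$ is an analytic subset of $X\setminus S_{p+1}$, empty or of pure dimension $p$;
\item $E_c\setminus S_p$ is $p$-negligible.
\end{enumerate}
In particular, either $E_c$ is $(n-k+1)$-negligible, or it contains a closed analytic subset of $X$ of dimension greater than $n-k$.
\end{thm}

To our knowledge this is new even for the Euclidean ball. By \eqref{example}, the range of $p$ is optimal. Two questions are left open: whether a lower stratum extends analytically across the higher ones when $k\geq3$, and whether the remainder has Hausdorff dimension at most $2(n-k)$.

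Our application is to the Dirichlet problem
\begin{equation}\label{dirichlet}
\sigma_k(\lambda)=\psi,\quad \lambda\in\Gamma_k,\qquad u|_{\p X}=\varphi,
\end{equation}
where $\lambda$ denotes the eigenvalues of $\chi+\ddb u$. Collins-Picard \cite{CP} solved \eqref{dirichlet} on compact Hermitian manifolds with boundary, given a smooth subsolution. We call $\underline u$ a \emph{weak subsolution} if it is smooth near $\p X$, equals $\varphi$ on $\p X$, and, for some $\delta>0$, is locally a decreasing limit of smooth functions $v$ for which the eigenvalues of $\chi-\delta\alpha+\ddb v$ lie in $\Gamma_k\cap\{\sigma_k\geq\psi\}$. Away from the boundary, such a function may equal $-\infty$ on a dense set.

\begin{thm}\label{thm-dirichlet}
Let $(X,\alpha)$ be a compact connected Hermitian manifold with non-empty boundary, let $2\leq k\leq n$, and let $\chi$, $\varphi$ and $\psi>0$ be smooth. Then \eqref{dirichlet} has a smooth solution if and only if there is a weak subsolution whose Lelong number vanishes at some point of each compact irreducible subvariety of dimension greater than $n-k$ in the interior of $X$.
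\end{thm}

The main new tool is a substitute for the attenuation of singularities of Kiselman \cite{Ki} and Demailly \cite{De92}. We iterate a sup-convolution whose radius is prescribed by the previous step. Sup-convolution is classical, and regularization on Hermitian manifolds is studied in \cite{Xu}; the point here is that the radius may vary with the function. We then take Hessian currents of the resulting functions. Their mass is bounded in the spirit of the Oka inequality of Forn\ae ss-Sibony \cite{FS}, and their limit is closed by an argument in the spirit of the Skoda-El Mir theorem \cite{EM}.

In \S 2 we reduce Theorem \ref{thm-main} to a statement about a single dimension, and \S 3 collects the estimates we need. The attenuation is carried out in \S 4 and the mass estimate in \S 5. In \S 6 we identify the limit current. Theorem \ref{thm-dirichlet} is proved in \S 7.

\section{Setup}

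\subsection{Notation}
Theorem \ref{thm-main} will be deduced from a local statement. In \S\S 3--6 we work in coordinates, and $B_r$ is the ball of radius $r$ about the origin. After shrinking the chart and adding $C|z|^2-C'$ to $u$, we may assume that $\chi=0$, that $u\leq-1$, and that $u$ is a decreasing limit of admissible functions near $\overline B_4$.

For real $(1,1)$ forms we write $T\in\Gamma_k$ and $\sigma_j(T)$ in terms of the eigenvalues with respect to $\alpha$, and $T\succeq T'$ if $T-T'\in\G$. By G\aa rding's inequality, $T_1\wedge\dots\wedge T_j\wedge\alpha^{n-j}\geq0$ whenever $T_1,\dots,T_j\in\overline\Gamma_j$. A smooth function of $(z,v_1,\dots,v_m)$ which is convex, and increasing in each $v_i$, is admissible if the $v_i$ are. This applies in particular to regularized maxima.

Constants $C$ may depend on $\alpha$, on $u$ and on the thresholds $a,b,c$. They never depend on the large parameters $s,t,i,I$ below.

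\subsection{Induction on the dimension}
Sections 3--6 are devoted to the following result.

\begin{thm}\label{thm-step}
Let $n-k+1\leq p\leq n-1$ and $0<a<b<c$, and suppose that $E_a$ is $(p+1)$-negligible in $B_4$. Then there is an analytic subset $V$ of $B_{1/2}$, empty or of pure dimension $p$, such that $V\subset E_b$ and $E_c\setminus V$ is $p$-negligible in $B_{1/2}$.
\end{thm}

We first explain how this implies Theorem \ref{thm-main}. Suppose that $S_{p+1}$ has been constructed, and that every point outside it has a neighborhood in which $E_a$ is $(p+1)$-negligible for some $a<c$. This holds for $p=n-1$, because $E_a\subset\{u=-\infty\}$.

Center the chart at such a point, choose $a<b_0<c_0<c$, and let $V_0$ be given by Theorem \ref{thm-step} for $(b_0,c_0)$. Let $V$ be the union of the irreducible components of $V_0$ which lie in $E_c$. Only finitely many other components meet $B_{1/4}$, so for some $b_1\in(c_0,c)$ none of these lies in $E_{b_1}$. Take $c_1\in(b_1,c)$, and let $V_1$ correspond to $(b_1,c_1)$. Since $V_1\subset E_{c_0}$, the set $V_1\setminus V_0$ is $p$-negligible, so $V_1$ is a union of components of $V_0$. Hence $V_1\cap B_{1/4}\subset V$, and $E_{c_1}\setminus V$ is $p$-negligible in $B_{1/4}$.

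It follows that $V\cap B_{1/4}$ is the set of points of $B_{1/4}$ having no neighborhood in which $E_c$ is $p$-negligible. This description is intrinsic, so the local sets $V$ patch to an analytic subset of $X\setminus S_{p+1}$. Let $S_p$ be its union with $S_{p+1}$. The inductive hypothesis now holds for $S_p$, and Theorem \ref{thm-main} follows.

\section{Preliminary Estimates}

\begin{lem}\label{lem-alg}
Let $T\in\G$ and $0\leq j\leq k-1$. For every $(1,0)$ form $\xi$,
\[
|T^j|\leq C\sigma_j(T),\qquad
|\xi\wedge T^j|^2\leq C\sigma_j(T)\,\frac{\sqrt{-1}\xi\wedge\bar\xi\wedge T^j\wedge\alpha^{n-j-1}}{\alpha^n}.
\]
\end{lem}

\noindent{\it Proof:} Let $\Delta_j=\sigma_j^2-\sigma_{j+1}\sigma_{j-1}$, and let $(\lambda|i)$ denote $\lambda$ with its $i$-th entry deleted. Expanding in $\lambda_i$ gives
\begin{equation}\label{newton}
\Delta_j(\lambda|i)=\sigma_j(\lambda)\sigma_j(\lambda|i)-\sigma_{j+1}(\lambda)\sigma_{j-1}(\lambda|i).
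\end{equation}
Together with $\sum_i\mu_i^2\sigma_{j-1}(\mu|i)=\sigma_1\sigma_j-(j+1)\sigma_{j+1}$, this yields
\[
(j+1)\Delta_j(\mu)=\sigma_j(\mu)^2+\sum_i\mu_i^2\,\Delta_{j-1}(\mu|i)
\]
for every real vector $\mu$. By induction, $(j+1)\Delta_j(\mu)\geq\sigma_j(\mu^2)$, where $\mu^2=(\mu_i^2)$. For $\lambda\in\G$, \eqref{newton} therefore gives
\[
\sigma_j(\lambda^2|i)\leq(j+1)\,\sigma_j(\lambda)\,\sigma_j(\lambda|i).
\]
Now diagonalize $T$. Summing over $i$ gives the first inequality, and summing with weights $|\xi_i|^2$ gives the second. \qed

\medskip
The form $(\ddb v)^j$ is closed, so we may move $\ddb$ onto a cutoff times a power of $\alpha$. Induction and Lemma \ref{lem-alg} give the Chern-Levine-Nirenberg inequality: for admissible $v,w$, for $j\leq k-1$ and for $r<r'$,
\begin{equation}\label{cln}
\int_{B_r}\ddb w\wedge(\ddb v)^j\wedge\alpha^{n-j-1}\leq C\,\|w\|_{L^\infty(B_{r'})}\|v\|^j_{L^\infty(B_{r'})}.
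\end{equation}

\begin{lem}\label{lem-contract}
Let $T\in\G$ satisfy $T(e,\bar e)=-\Lambda<0$ for a unit vector $e$. Let $\pi$ be the orthogonal projection onto $\C e$, let $0<\epsilon<1$, and let $M=1-\epsilon\pi$. Then
\[
M^*T\succeq\frac{\epsilon\Lambda}{n}\,\alpha+\epsilon(1-\epsilon)\Lambda\,\pi^*\alpha .
\]
\end{lem}

\noindent{\it Proof:} By continuity we may take $T\in\Gamma_k$. Let $T'=(1-\pi)^*T$. Averaging $T$ with its reflection in $e^\perp$ shows that $T'-\Lambda\pi^*\alpha\in\Gamma_k$, so $\sigma_k(T')>\Lambda\sigma_{k-1}(T')$. The roots of $t\mapsto\sigma_k(T'-t\alpha)$ are positive, and their reciprocals sum to $(n-k+1)\sigma_{k-1}(T')/\sigma_k(T')$. Thus $T'\succeq\Lambda\alpha/n$. Finally,
\[
M^*T=(1-\epsilon)T+\epsilon T'+\epsilon(1-\epsilon)\Lambda\pi^*\alpha. \qquad\qed
\]

\begin{lem}\label{lem-smooth}
Let $f$ be continuous. Suppose that at each point $x$ it is touched from below, on a ball of fixed radius, by a smooth function $f_x$ with $\ddb f_x(x)\in\G$, and that the $f_x$ are bounded in $C^2$. Then $f$ is semiconvex, and for some $A$ the mollifications $f*\varrho_\delta+A\delta|z|^2$ are admissible on compact sets for small $\delta$.
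\end{lem}

\noindent{\it Proof:} Semiconvexity is clear. The singular part of $\ddb f$ is nonnegative. Its density $T$ dominates $\ddb f_x(x)$ at almost every $x$, so $T\in\G$ and $T+A_0\alpha\geq0$ for some $A_0$. Freeze $\alpha$ on a ball of radius $\delta$. By the min-max principle, this changes the eigenvalues of $T+A_0\alpha$ by factors $1+O(\delta)$. So $T+O(\delta)\alpha$ lies in the frozen cone, which is convex, and we may average. \qed

\medskip
The next lemma turns smallness of projections into strict positivity. Its proof adapts Alexandrov's maximum principle.

\begin{lem}\label{lem-thin}
Let $1\leq j\leq n$ and $d=n-j+1$. Let $K\subset\overline B_2$ be compact, and suppose that its projections to the coordinate $d$-planes have measure less than $\delta$. Then there is a smooth function $\phi$ on $\overline B_3$ with
\[
-C\delta^{1/2d}\leq\phi\leq0,\qquad \ddb\phi\in\Gamma_j\ \text{on }\overline B_3,\qquad \ddb\phi-\alpha\in\Gamma_j\ \text{on }K.
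\]
\end{lem}

\noindent{\it Proof:} Let $\mathcal F$ be the family of negative smooth functions on $\overline B_3$ satisfying the last two conditions, and let $h=\sup\mathcal F$. The family contains $C(|z|^2-9)-\epsilon$ for all $\epsilon>0$ and is stable under fine regularized maxima. So $h$ is lower semicontinuous and vanishes on $\p B_3$. By compactness it suffices to bound $\mu=-\min h$.

At a point $x$ with $h(x)<0$, no smooth $g$ satisfying the two conditions at $x$ can touch $h$ from below. Otherwise, for small $r$ and $\epsilon$, the function $g+\epsilon(r^2/2-|z-x|^2)$ would lie below some member of $\mathcal F$ on $\p B(x,r)$. Gluing the two would give a member of $\mathcal F$ exceeding $h$ at $x$.

Let $h^*(y)=\max_x(x\cdot y-h(x))$. Take $|y|<\mu/6$ at which this convex function is twice differentiable, with real Hessian $H$. The maximum is attained at $x=\nabla h^*(y)$, and $h(x)<0$. For each $\epsilon>0$, $h$ is touched from below at $x$ by a quadratic polynomial $g$ with Hessian $(H+\epsilon)^{-1}>0$. Hence $x\in K$ and $\ddb g-\alpha\notin\Gamma_j$.

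The $j$-th largest eigenvalue of $\ddb g$ is therefore at most $C$. So the quadratic form $(H+\epsilon)^{-1}$ is at most $C$ on some complex $d$-plane, and $H+\epsilon$ dominates $C^{-1}$ times the orthogonal projection onto that plane. Taking $\epsilon$ small, we get $H\geq C^{-1}$ on some coordinate $d$-plane $P$.

Let $A_P$ be the set of such $y$, and restrict $h^*$ to a translate of $P$. On $A_P$, the Hessian determinant of the restriction is at least $C^{-1}$, and its gradient lies in the projection of $K$. Each slice of $A_P$ thus has measure at most $C\delta$. By Fubini's theorem, $\mu^{2n}\leq C\delta\mu^{2n-2d}$. \qed

\begin{lem}\label{lem-comp}
Let $O\subset\C^j$ be pseudoconvex. Let $f,g$ be smooth on $O$, with $g$ plurisubharmonic and $\{f\leq g\}$ compact. Then
\[
\int_{\{f<g\}}(\ddb g)^j\leq\int_{\{f\leq g\}}|(\ddb f)^j|.
\]
\end{lem}

\noindent{\it Proof:} Shrinking $O$, we may assume that it is smooth and strictly pseudoconvex. Let $\Omega$ be a smooth volume form exceeding $|(\ddb f)^j|$ on $\{f\leq g\}$ and $(\ddb g)^j$ on $\{g\leq f\}$. By \cite{CKNS} there is a smooth plurisubharmonic $h$ with $(\ddb h)^j=\Omega$ and $h=g$ on $\p O$. The function $h-\min(f,g)$ has no interior maximum, so $h\leq g$. The comparison principle \cite{BT} gives $\int_O(\ddb g)^j\leq\int_O\Omega$. Now let $\Omega$ decrease to its infimum. \qed

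\begin{lem}\label{lem-mean}
Let $V$ be an analytic set of pure dimension $p\geq n-k+1$, and let $x\in V$. For small $r$ there is a constant $C$ such that $f(x)\leq C\int_{V\cap B(x,r)}f\alpha^p$ for all admissible $f\geq0$.
\end{lem}

\noindent{\it Proof:} Take $x=0$ and $\alpha(0)=\alpha_0:=\ddb|z|^2$. Put $\rho=(r^2-|z|^2)_+$ and $I(r)=\int_Vf\rho^2\alpha_0^p$. Any $p$ entries of a vector in $\G$ have nonnegative sum, so $\ddb f\wedge\alpha^{p-1}\geq0$ on $V$. By Stokes' theorem,
\[
0\leq\int_Vf\,\ddb(\rho^3\alpha^{p-1})\leq\frac3p\int_Vf\,\big(2r^2(1+Cr)\rho-(p+2)\rho^2\big)\,\alpha_0^p.
\]
That is, $(2p+4)I\leq r(1+Cr)I'$. Hence $e^{Cr}r^{-2p-4}I(r)$ is increasing, and its limit at $0$ is at least $C^{-1}f(0)$. \qed

\section{Attenuation of the Poles}

Our aim in this section is to replace $u$ by smooth admissible functions which see only the poles of strength at least $b$.

\begin{prop}\label{prop-depth}
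Let $0<b<c$. For $s_0$ large, put $s_{i+1}=s_i^4$ and $L_i=s_i^{4n}$. There are smooth functions $\tau_i$ near $\overline B_2$ and compact sets $Z_i\subset\overline B_2$ such that $-\tau_i$ is admissible, $\sqrt{s_i}\leq\tau_i\leq CL_i$, and the following hold for $x\in\overline B_2$.
\begin{enumerate}
\item[(i)] If $x\in E_c$, then $\tau_i\geq L_i$ on $B(x,e^{-L_i})$ for all large $i$.
\item[(ii)] If $\tau_i(x)\geq2s_{i+1}$ for all large $i$, then $x\in E_b$.
\item[(iii)] If $x\notin Z_i$ and $\tau_i(x)\leq4s_{i+1}$, then $\tau_{i+1}(x)\leq\max(\tau_i(x)-2,\,s_{i+1})$.
\item[(iv)] $Z_i$ is covered by balls whose radii satisfy $\sum r^{2(n-k+1)}\leq C\exp(-s_i^{1/8})$.
\end{enumerate}
\end{prop}

\subsection{Setup}
For $x\in B_3$ define
\[
\Phi(x,t)=\sup_{y\in\overline B_4}\big(u(y)-e^{2t}|x-y|^2_{\alpha(x)}\big).
\]
This function is continuous, and nonincreasing in $t$. By Dini's theorem, $\max(\Phi,-\Lambda)$ is a uniform limit from above, for $t$ in a compact range, of the same expressions formed from admissible functions with values in $[-\Lambda,0]$.

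Suppose for the moment that $u$ is such a function. Let $\tau$ be smooth with $e^{2\tau}\gg\Lambda$, and let $w(x)=\Phi(x,\tau(x))$. Fix $x_0$ and a maximizer $y_0$, and write
\[
h=x_0-y_0,\qquad E=e^{2\tau(x_0)},\qquad P=E|h|_\alpha^2\leq\Lambda.
\]
Then $y_0$ is an interior point. Choose a linear isometry $J=1+O(|h|)$ from $\alpha(x_0)$ to $\alpha(y_0)$, and set $S=J^*\ddb u(y_0)\in\G$.

Given a linear map $M$ of norm at most $1$, substitute $y=y_0+JM(x-x_0)$ in the definition of $\Phi$. This gives a smooth function $w_M$ touching $w$ from below at $x_0$. The penalty is now the squared norm of a holomorphic section for the metric $e^{2\tau}\alpha$, so its Levi form is given by the Chern connection and curvature of that metric. With $B\eta=2\p\tau(\eta)h$, we obtain at $x_0$
\begin{equation}\label{support}
\ddb w_M\geq M^*S-2P\ddb\tau-2E\,(1-M+B)^*\alpha-C_0P\alpha,
\end{equation}
where $C_0\geq1$ depends only on $\alpha$. Since $y_0$ is a maximizer, we also have
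\begin{equation}\label{gradient}
\p w_M(\eta)=-E\langle\eta,h\rangle_\alpha-2P\,\p\tau(\eta)+O(P|\eta|).
\end{equation}

\subsection{Iteration with variable radius}

\begin{lem}\label{lem-iter}
Let $s$ be large, $\epsilon=s^{-1/4}$, $L=s^{4n}$ and $\beta\in[b,c]$. There is a smooth $\tau$ near $\overline B_2$, with $-\tau$ admissible and $\sqrt s\leq\tau\leq CL$, such that:
\begin{enumerate}
\item[(a)] if $t\geq s$ and $\Phi(x,t)\geq-(1-\epsilon)\beta t$, then $\tau(x)\leq t$;
\item[(b)] if $\tau(x)<L$, then $\Phi(x,t)>-(1+\epsilon)\beta t$ for some $t\in[\sqrt s,\tau(x)-3]$.
\end{enumerate}
\end{lem}

\noindent{\it Proof:} Take $\Lambda=3cL$, and replace $u$ by an admissible function as above, so that $\max(\Phi,-\Lambda)$ increases by at most $1$ in the relevant range of $t$. Let $g=s^{1/8}$, $m_*=\lceil s^{3/8}\rceil$, and $\tau^0=\sqrt s+C_1(9-|z|^2)$, where $-\ddb\tau^0\geq2C_0\alpha$. We construct smooth functions $\tau^1,\dots,\tau^{m_*}$ with
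\begin{equation}\label{recursion}
\tau^{m+1}=-\beta^{-1}\Phi(x,\tau^m)+\tau^0+(m+1)g+O(1),
\end{equation}
each of which satisfies
\begin{equation}\label{hyp}
|\nabla\tau|\leq e^{\tau-g/2},\qquad -\ddb\tau\succeq C_0\alpha+L^{-4}\sq{\tau}.
\end{equation}
Note that $\tau^0$ satisfies \eqref{hyp}. As $\Phi$ is nonpositive and monotone in $t$, \eqref{recursion} implies inductively that $\tau^{m+1}\geq\tau^m+g-C$.

Let $\tau=\tau^m$ and $w=\Phi(x,\tau)$. In \eqref{support} we choose the unitary map $M=\exp(B-B^\dagger)$, where $B^\dagger$ is the adjoint of $B$. Then $M^*S\in\G$, and
\[
|(1-M+B)\eta|\leq|B^\dagger\eta|+\|B\|\,\big(|B\eta|+|B^\dagger\eta|\big).
\]
By \eqref{hyp}, we have $\|B\|^2\leq Ce^{-g}P$ and $E|B^\dagger\eta|^2\leq Ce^{-g}|E\langle\eta,h\rangle_\alpha|^2$. Also $E|B\eta|^2=4P|\p\tau(\eta)|^2$. Using \eqref{gradient}, we get
\[
E\,(1-M+B)^*\alpha\leq Ce^{-g}\big(\sq{w_M}+P^2\sq{\tau}+P^2\alpha\big).
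\]
Since $e^{-g}$ is smaller than any fixed negative power of $L$, \eqref{support} and \eqref{hyp} give
\[
\ddb w_M+Ce^{-g}\sq{w_M}\in\G .
\]

Let $\gamma(t)=t+L^{-3}t^2$, so that $\gamma(t)=t+O(L^{-1})$ on $[-\Lambda,0]$. Then $\ddb\gamma(w_M)\in\G$ at $x_0$. Lemma \ref{lem-smooth} provides an admissible $\tilde w$, as close as we wish to $\gamma(w)$, on a slightly smaller ball. By \eqref{gradient} it satisfies $|\nabla\tilde w|\leq CLe^{\tau^m}$. Define
\[
\tau^{m+1}=-\beta^{-1}\gamma(\tilde w)+\tau^0+(m+1)g.
\]
Then \eqref{recursion} holds. The first part of \eqref{hyp} follows from $\tau^{m+1}\geq\tau^m+g-C$, and the second from $\gamma''=2L^{-3}$.

Set $\tau=\tau^{m_*}$. In the situation of (a), $\tau^m(x)\leq t$ implies
\[
\tau^{m+1}(x)\leq(1-\epsilon)t+C\sqrt s\leq t,
\]
which proves (a). If (b) failed, we would have $\tau^{m+1}(x)\geq(1+\epsilon)\tau^m(x)$ for every $m<m_*$. Then $\tau(x)\geq(1+\epsilon)^{m_*}>L$, a contradiction. \qed

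\subsection{A three circles estimate}
For $k<n$, the profile $t\mapsto\Phi(x,t)$ need not be convex. The next lemma shows that convexity fails only on a very small set.

\begin{lem}\label{lem-circles}
Fix $N$ and let $\gamma=1/(7k)$. Let $t$ be large, $1\leq\Lambda\leq t^N$ and $\Psi=\max(\Phi,-\Lambda)$. The compact set
\[
Y_t=\{x\in\overline B_2:\ \Psi(x,t-1)+\Psi(x,t+1)-2\Psi(x,t)\leq-e^{-\gamma t}\}
\]
is covered by balls whose radii satisfy $\sum r^{2(n-k+1)}\leq e^{-t}$.
\end{lem}

\noindent{\it Proof:} Let $\kappa=e^{-\gamma t}/20$ and $r=e^{-(1+2\gamma)t}$. Replace $u$ by an admissible function with values in $[-\Lambda,0]$ whose $\Phi$ is within $\kappa$ of $\Psi$ on $[t-1,t+1]$. By \eqref{gradient}, this $\Phi$ has Lipschitz constant at most $C\sqrt\Lambda e^t$ in $x$. Its second difference is therefore at most $-12\kappa$ on the $r$-neighborhood $Y$ of $Y_t$.

For $\beta\in\kappa\mathbb Z\cap[0,\Lambda]$ set
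\[
W_\beta(x)=\max_{|t'-t|\leq1}\big(\Phi(x,t')+\beta(t'-t)+\kappa(t'-t)^2\big)+C\Lambda|x|^2 .
\]
By \eqref{support} with $M=1$ and $\tau$ constant, Lemma \ref{lem-smooth} applies to $W_\beta$. Moreover $|W_\beta|\leq C\Lambda$. By \eqref{cln} and Fatou's lemma, the pointwise Hessian satisfies
\begin{equation}\label{Wmass}
\int_{B_{5/2}}\sigma_k(\ddb W_\beta)\leq C\Lambda^k .
\end{equation}

Let $x\in Y$, and choose $\beta$ within $\kappa$ of $\frac12(\Phi(x,t-1)-\Phi(x,t+1))$. The maximum is then attained at an interior $t'$. Let $y=x-h$ be a corresponding maximizer. For complex $\zeta$ near $0$, the competitors $(x-e^{-\zeta}h,\ t'+\operatorname{Re}\zeta)$ all have the same penalty $P$. Taking the Laplacian in $\zeta$ gives $\ddb u(y)(h,\bar h)\leq-\kappa/2$. So $S$ takes a value at most $-\kappa E/(4\Lambda)$ on some unit vector.

Insert in \eqref{support} the map $M$ of Lemma \ref{lem-contract}, with $\epsilon=\kappa/(16\Lambda)$. The last term in that lemma absorbs $2E(1-M)^*\alpha$. If $W_\beta$ is twice differentiable at $x$, we conclude that
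\[
\ddb W_\beta(x)\succeq C^{-1}\kappa^2\Lambda^{-2}E\,\alpha\succeq e^{(2-3\gamma)t}\alpha .
\]
There are at most $2\Lambda/\kappa$ values of $\beta$, so \eqref{Wmass} gives $|Y|\leq e^{(-2k+(3k+2)\gamma)t}$. Cover $Y_t$ by $Cr^{-2n}|Y|$ balls of radius $r$. The sum in the statement is then at most
\[
Cr^{2-2k}|Y|\leq Ce^{(-2+(7k-2)\gamma)t}\leq e^{-t}. \qquad\qed
\]

\subsection{Proof of Proposition \ref{prop-depth}}
Let $\epsilon_i=s_i^{-1/4}$, $\beta_0=b$ and $\beta_{i+1}=(1+4\epsilon_i)\beta_i$. Take $s_0$ so large that $\sup_i(1+\epsilon_i)\beta_i<c$. Let $\tau_i$ be given by Lemma \ref{lem-iter} for $(s_i,\beta_i)$. Let $t_0=\lceil s_i^{1/8}\rceil$ and $\Lambda=2cL_i$, and let $Z_i$ be the union of the $Y_t$ over the integers $t\in[t_0,L_i]$. Then (iv) holds.

If $x\in E_c$ and $c'<c$, then $\Phi(x',t)\leq-c't+C(x,c')$ whenever $|x'-x|\leq e^{-t}$. So (i) follows from (b). Under the hypothesis of (ii), (a) gives $\Phi(x,t)<-(1-\epsilon_i)bt$ for $t\in[s_i,s_{i+1}]$ and all large $i$. Hence $\nu(u,x)\geq b$.

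For (iii), let $t$ be given by (b), and put $t'=\max(\tau_i(x)-2,s_{i+1})$. Since $x\notin Z_i$, the values of $\Psi(x,\cdot)$ at the integers of $[t_0,L_i]$ lie below their chords up to an error of at most $1$. Suppose that $\Phi(x,t')<-(1+2\epsilon_i)\beta_it'$. We use the chord from $t_0$ to $\lceil t'\rceil$, together with $\Psi(x,t_0)\leq0$, and find
\[
-(1+\epsilon_i)\beta_it<\Psi(x,\lfloor t\rfloor)\leq-(1+2\epsilon_i)\beta_i(t-t_0-1)+1 .
\]
This is impossible, since $\epsilon_it\geq s_i^{1/4}\gg t_0$. Therefore $\Phi(x,t')\geq-(1-\epsilon_{i+1})\beta_{i+1}t'$, and (a) gives $\tau_{i+1}(x)\leq t'$. \qed

\section{Mass Estimate}

From here to the end of \S 6 we are in the setting of Theorem \ref{thm-step}, and $j=n-p\in[1,k-1]$. We keep the notation of Proposition \ref{prop-depth}, and set
\[
T_i=-\ddb\tau_i,\qquad D_i=\{x\in\overline B_2:\ \tau_i(x)\geq2s_{i+1}\}.
\]
Inequality \eqref{cln} bounds the mass of $T_i^j$ only by a power of $L_i$. We need a bound independent of $i$ in the region where $\tau_i$ is large.

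\begin{prop}\label{prop-mass}
For all large $I$,
\[
\int_{B_1\cap\{\tau_I>4s_I\}}\sigma_j(T_I)\leq C.
\]
\end{prop}

\subsection{Generic fibers}
By (iii),
\begin{equation}\label{nested}
D_{i+1}\subset D_i\cup Z_i .
\end{equation}
Let $F$ be a holomorphic map to $\C^d$, with $d\geq n-k+1$, defined near a compact set $Q\subset\overline B_2$. By (iv) and the Borel-Cantelli lemma, almost every fiber $\Pi=Q\cap F^{-1}(z')$ misses $Z_i$ for all large $i$. Combining \eqref{nested} and (ii), we obtain:
\begin{equation}\label{fiber}
\text{for a.e.\ $z'$, the sets $D_i\cap\Pi$ eventually decrease to a compact subset of $E_b$.}
\end{equation}
Now $E_b$ is $(p+1)$-negligible. So the measure of the projection of $D_i$ to any coordinate $(p+1)$-plane tends to zero.

Let $\delta>0$ be small, depending only on $\alpha$ and $n$. Fix $i_0$ large, and apply Lemma \ref{lem-thin} to $D_{i_0}$ with the cone $\Gamma_j$, and to each $Z_i$, $i\geq i_0$, with the cone $\Gamma_k$. This gives functions $\phi'$ and $\phi_i$, with
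\[
\|\phi_i\|_\infty\leq C\exp(-s_i^{1/8}/2n).
\]
For $I>i_0$ put $H=\sum_{i_0\leq i<I}\phi_i$ and $\phi=\phi'+H$. If $i_0$ is large, then $-\delta\leq\phi\leq0$ and $\ddb\phi\in\Gamma_j$. By \eqref{nested},
\begin{equation}\label{strict}
\ddb\phi-\alpha\in\Gamma_j\quad\text{on}\quad D:=\bigcup_{i_0\leq i<I}D_i .
\end{equation}

\subsection{Gluing the levels}
Let $\theta$ be a cutoff with $\theta=1$ on $(-\infty,2]$ and $\theta=0$ on $[3,\infty)$, and put $\theta_i=\theta(\tau_i/s_{i+1})$. Let $\mu$ be a smooth convex function with $\mu(t)=\max(t,0)$ for $|t|\geq1$. Define
\[
f=f_I=\tau_I-\sum_{i=i_0}^{I-1}\theta_i\theta_{i+1}\cdots\theta_{I-1}\,\mu(\tau_{i+1}-\tau_i),\qquad T=-\ddb f .
\]
Outside $D$ all the $\theta_i$ equal $1$, so
\begin{equation}\label{outside}
f\leq\tau_{i_0}\leq C\quad\text{outside }D.
\end{equation}

Given $x\in B_2$, let $l$ be the largest index in $[i_0,I-1]$ with $x\in Z_l$, or $l=i_0-1$ if there is none. Let $e$ be the least index in $(l,I-1]$ with $\tau_e(x)\leq4s_{e+1}$, or $e=I$ if there is none. By (iii), $\tau_i(x)\leq4s_i$ for $e<i\leq I$, whereas $\tau_{i+1}\geq s_i^2$. The terms with $i>e$ therefore telescope, and $f=f_{\min(e+1,I)}$ near $x$. There are two cases.

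\smallskip
Case 1: $e>l+1$ or $l=i_0-1$. Then either $\theta_{e-1}=0$ near $x$, or $e=i_0$. So near $x$ we have $f=\tau_I$ if $e=I$, and otherwise
\[
f=\tau_{e+1}-\theta_e\,\mu(\tau_{e+1}-\tau_e).
\]
If $\tau_e(x)<2s_{e+1}$, then $-f$ is a regularized maximum of $-\tau_e$ and $-\tau_{e+1}$ near $x$. If not, (iii) gives $\tau_{e+1}(x)\leq\tau_e(x)-2$, and $f=\tau_{e+1}$ near $x$. In every case $f(x)>0$ and $T(x)\in\G$.

\smallskip
Case 2: $e=l+1$ and $l\geq i_0$. Let $N_l\subset Z_l$ be the set of such points, and let $N=\bigcup N_l$. Near $x$, $f$ is a function of $\tau_{i_0},\dots,\tau_{l+2}$ whose derivatives of order at most two are bounded by $s_l^C$.

\subsection{Integration by parts}
Choose equally spaced radii $3/2=r_0>\dots>r_j=1$, and a constant $A$ with $A\alpha-\ddb|z|^2\geq\alpha$. For $1\leq m\leq j$ set
\[
\rho=r_{m-1}^2-|z|^2+A\phi,\qquad \zeta=G(\rho),\qquad G(t)=e^{Kt}\max(t,0)^4 ,
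\]
where $K$ is a large constant. Then $G''\geq KG'\geq K^2G$. The function $\zeta$ is supported in $\overline B_{r_{m-1}}$, and $\zeta\geq C^{-1}$ on $B_{r_m}$ by the choice of $\delta$. Stokes' theorem gives
\begin{equation}\label{parts}
\int\zeta\,T^m\wedge\alpha^{n-m}=-\int f\,\Xi,\qquad \Xi=\ddb(\zeta\alpha^{n-m})\wedge T^{m-1}.
\end{equation}

We first show that $N$ contributes at most $C$ to each side, in absolute value. On $N_l$ we use the admissible function
\[
U=|z|^2+(H+1)^2+\sum_{i=i_0}^{l+2}(2CL_i-\tau_i)^2,
\]
where $C$ is the constant in the bound $\tau_i\leq CL_i$. Both $f$ and $\zeta$ are functions of $z$, $H$ and these $\tau_i$, with $C^2$ norms at most $s_l^C$. For $|t|,|t'|\leq s_l^{-C}$, the functions $U\pm(tf+t'\zeta)$ are convex in these variables and increasing in $H$ and $-\tau_i$. So they are admissible. Also $C\ddb U\succeq\alpha+\sq{\zeta}$.

By Lemma \ref{lem-alg} and G\aa rding's inequality, the norms of
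\[
(\ddb(U+tf+t'\zeta))^m,\quad (\ddb(U+tf))^{m-1},\quad d\zeta\wedge(\ddb(U+tf))^{m-1}
\]
are at most $C\sigma_m(\ddb U)$. These forms are polynomials in $(t,t')$. Extracting coefficients, we get
\[
|T^m|+|f\,\Xi|\leq s_l^C\,\sigma_m(\ddb U)\quad\text{on }N_l.
\]
Now $\ddb\phi_l\succeq\alpha$ on $Z_l$, and $m\leq k-1$. So \eqref{cln} gives
\begin{equation}\label{small}
\int_{Z_l\cap B_{3/2}}\sigma_m(\ddb U)\leq C\int_{B_{3/2}}\ddb\phi_l\wedge(\ddb U)^m\wedge\alpha^{n-m-1}\leq s_l^C\|\phi_l\|_\infty .
\end{equation}
The resulting bounds are summable in $l$.

Outside $N$ we have $T\in\G$. Write $\Theta=T^{m-1}\wedge\alpha^{n-m}$, $\sigma=\alpha\wedge\Theta$ and $Q=\sq{\rho}\wedge\Theta$. Lemma \ref{lem-alg} controls the torsion terms, and we obtain
\begin{align*}
\Xi&\geq G'\ddb\rho\wedge\Theta+G''Q-CG'\sqrt{Q\sigma}-CG\sigma\\
&\geq G'\big(\ddb\rho\wedge\Theta-CK^{-1}\sigma\big),
\end{align*}
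with $C$ depending only on $\alpha$. Fix $K\geq C$. Then $\Xi\geq-C\sigma$ outside $N$, and $\Xi\geq0$ on $D\setminus N$ by \eqref{strict}. Since $f>0$ outside $N$, \eqref{outside} and \eqref{parts} give
\[
\int_{B_{r_m}\setminus N}\sigma_m(T)\leq C+C\int_{B_{r_{m-1}}\setminus N}\sigma_{m-1}(T).
\]
By induction on $m$, $\int_{B_1\setminus N}\sigma_j(T)\leq C$.

Finally, let $\tau_I(x)>4s_I$ and $x\notin Z_{I-1}$. Then $l\leq I-2$ and $e=I$, so $x\notin N$ and $f=\tau_I$ near $x$. The integral of $\sigma_j(T_I)$ over $Z_{I-1}\cap B_1$ is bounded as in \eqref{small}. This proves Proposition \ref{prop-mass}. \qed

\section{The Limit Current}

\subsection{Closedness}
Let $0\leq\vartheta\leq1$ be smooth, equal to $0$ on $(-\infty,2n+1]$ and to $1$ on $[3n,\infty)$. Define
\[
R_i=\vartheta\Big(\frac{\log\tau_i}{\log s_i}\Big)\,T_i^j .
\]
These currents have bidimension $(p,p)$, are supported in $D_i$, and satisfy $R_i\wedge\alpha^p\geq0$. By Lemma \ref{lem-alg} and Proposition \ref{prop-mass}, their masses on $B_1$ are bounded.

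We drop the index $i$. Let $\Lambda=s^{2n}$ and $v=-\log(1+\tau/\Lambda)$, so that
\[
\ddb v=\frac{T}{\tau+\Lambda}+\frac{\sq{\tau}}{(\tau+\Lambda)^2}.
\]
Since $j+1\leq k$, we have $T^{j+1}\wedge\alpha^{p-1}\geq0$. Integrating by parts against a cutoff gives
\[
\int_{B_{3/4}}\frac{\sq{\tau}\wedge T^j\wedge\alpha^{p-1}}{(\tau+\Lambda)^2}\leq C\int_{B_1}|v|\,\sigma_j(T)\leq C\log s .
\]
For the last inequality, we use Proposition \ref{prop-mass} on $\{\tau>4s\}$. On $\{\tau\leq4s\}$ we have $|v|\leq4s/\Lambda$, and the integral of $\sigma_j(T)$ there is at most $Cs^j$, by \eqref{cln} applied to a regularized maximum of $-\tau$ and $-5s$.

On the support of $dR_i$ we have $\tau\geq\Lambda$. The second inequality of Lemma \ref{lem-alg} and the Cauchy-Schwarz inequality now show that the mass of $dR_i$ on $B_{3/4}$ is at most $C(\log s_i)^{-1/2}$.

Pass to a subsequence along which $R_i$ and the measures $|R_i|$ converge weakly on $B_{3/4}$. The limit $R$ of $R_i$ is a closed real current of bidimension $(p,p)$ with measure coefficients. Since $|R_i|\leq CR_i\wedge\alpha^p$, we have
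\begin{equation}\label{trace}
R\wedge\alpha^p\geq0,\qquad \lim|R_i|\leq C\,R\wedge\alpha^p .
\end{equation}

\subsection{Lower bound on the slices}

\begin{lem}\label{lem-count}
Let $(z',z'')\in\C^p\times\C^j$ be holomorphic coordinates on an open subset of $B_{3/4}$, and let $\Omega$ be relatively compact and open in it. There is a function $m(z')$ such that
\[
\#(E_c\cap\Omega\cap\{z'=\mathrm{const}\})\leq m(z')\ \text{ a.e.},\qquad \int m\leq C\,(R\wedge\alpha^p)(\overline\Omega).
\]
\end{lem}

\noindent{\it Proof:} Since $E_b$ is $(p+1)$-negligible, for almost every fiber $\Pi=\{z'=\mathrm{const}\}$ the set $E_b\cap\Pi$ has projections of zero area to the axes of $z''$. Fix such a fiber which also satisfies \eqref{fiber}. Let $x\in E_c\cap\Pi$, and let $\Delta=\prod\Delta_l\subset\Pi$ be a small polydisc of radius $r$ centered at $x$. We claim that
\begin{equation}\label{atom}
\liminf_{i\to\infty}\int_\Delta\big|R_i|_\Pi\big|\geq c_0>0,
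\end{equation}
with $c_0$ independent of $x$ and $r$. Applying this to disjoint polydiscs, the lemma follows from Fatou's lemma and \eqref{trace}.

Let $K\ni x$ be the compact set to which $D_i\cap\overline\Delta$ decreases, and let $K_l$ be its projections to the axes. Fix $A$ large, and let $\eta=1/(8j)$. By the one-dimensional case of Lemma \ref{lem-thin}, there are smooth $h_l$ with $-\eta\leq h_l\leq0$ such that
\[
q_l=h_l-A|z''_l-x''_l|^2
\]
is subharmonic on a neighborhood of $\overline U_l$, for some open set $U_l\supset K_l$. On $O=\prod(U_l\cap\Delta_l)$ consider the plurisubharmonic function
\[
g=\tfrac18\log\big(|z''-x''|^2+e^{-2L_i}\big)+L_i\Big(\sum_lq_l-\eta\Big)\leq-\eta L_i .
\]

On $\p O\cap\p\Delta$ we have $g\leq-Ar^2L_i<-\tau_i$, if $A$ is large. The rest of $\p O$ lies in a compact set disjoint from $K$. There $\tau_i<2s_{i+1}<\eta L_i$ for large $i$. So $\{-\tau_i\leq g\}$ is compact in $O$, and on this set $R_i=T_i^j$.

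By (i), on a ball of radius $C^{-1}e^{-L_i}$ about $x$ we have $-\tau_i\leq-L_i<g$. The Monge-Amp\`ere mass of $g$ on this ball is at least that of its logarithmic term, which is bounded below. Lemma \ref{lem-comp} gives \eqref{atom}. \qed

\medskip
Lemma \ref{lem-count} has two consequences. First, $E_c\setminus\operatorname{supp}R$ is $p$-negligible in $B_{3/4}$. Second, we may run the whole argument with $(a,b)$ in place of $(b,c)$. This shows that the number of points of $E_b$ on the fibers of a linear surjection to $\C^p$, counted in a compact subset of $B_{3/4}$, is bounded by an integrable function.

\subsection{Analyticity}
We use three facts about a locally normal current of dimension $d$ in Euclidean space.
\begin{itemize}
\item Under weak convergence with locally bounded mass and boundary mass, the slices by a linear map to $\mathbb R^d$ converge almost everywhere along a subsequence. This follows from flat compactness and the slicing inequality \cite[4.2.17, 4.3.1]{Fe}.
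\item For a given linear map to $\mathbb R^d$, the atoms of almost all slices lie in one countably $d$-rectifiable set \cite[Theorem 7.4 and the proof of Theorem 8.1]{AK}.
\item If the mass measure is carried by a countably $d$-rectifiable set, then the current is integration over that set against a real multiplicity and a simple tangent $d$-vector \cite[Theorems 3.9 and 9.1]{AK}.
\end{itemize}

Let $F$ be a complex linear surjection to $\C^p$. By the first fact and \eqref{fiber}, almost every slice of $R$ is supported in $E_b\cap F^{-1}(z')$, which is locally finite. By the second fact, the measure $R\wedge F^*dV$ is carried by a countably $2p$-rectifiable set. Finitely many forms $F^*dV$ span the $(p,p)$ forms, so $R$ is carried by such a set.

The third fact now shows that $R$ has a simple tangent $2p$-vector at $|R|$-almost every point. This vector has type $(p,p)$, so it spans a complex plane, and it is positively oriented by \eqref{trace}. Thus $R$ is a closed positive current whose Lelong number is positive $|R|$-almost everywhere. Siu's theorem for closed positive currents \cite{Siu} gives
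\[
R=\sum_l\lambda_l[V_l],\qquad \lambda_l>0,
\]
with $V_l$ distinct irreducible analytic sets of dimension $p$.

Comparing slices, we see that almost every point of each $V_l$ lies in $E_b$. The integrable bound on the fibers of $E_b$, applied to the coordinate projections, shows that $\sum\operatorname{vol}(V_l)$ is locally finite. So the family $(V_l)$ is locally finite, and $V=\operatorname{supp}R$ is analytic of pure dimension $p$.

It remains to show that every point of $V\cap B_{1/2}$ lies in $E_b$. Let $b'<b$, and take the functions $\tau_i$ of Proposition \ref{prop-depth} for the pair $(b',b)$. The functions $\max(1-\tau_i/L_i,0)^3$ are admissible of class $C^2$, lie between $0$ and $1$, and tend to $0$ almost everywhere on $V$ by (i). By Lemma \ref{lem-mean} they tend to $0$ at every point of $V$. So $V\subset E_{b'}$ by (ii), and we let $b'\to b$. This completes the proof of Theorem \ref{thm-step}, and hence of Theorem \ref{thm-main}. \qed

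\section{The Dirichlet Problem}

We now prove Theorem \ref{thm-dirichlet}. For $\eta>0$, let $\mathcal K_\eta$ be the set of $(1,1)$ forms $T$ such that $\chi-\eta\alpha+T\in\Gamma_k$ and $\sigma_k(\chi-\eta\alpha+T)\geq\psi$. It is convex on each fiber.

Suppose first that $u$ solves \eqref{dirichlet}. Solve the linearized equation with right hand side $1$ and zero boundary values. Adding a small multiple of the solution to $u$ gives a smooth weak subsolution.

Conversely, let $\underline u$ be as in the theorem, with constant $\delta$. Adding a constant to $\underline u$ and $\varphi$, we may assume $\underline u\leq0$. For each $c>0$, the set $E_c$ avoids a fixed neighborhood of $\p X$, so a closed analytic subset of the interior contained in $E_c$ is compact. By hypothesis and Theorem \ref{thm-main}, $E_c$ is $(n-k+1)$-negligible.

Let $X'$ be a compact subset of the interior such that $\underline u$ is smooth on a collar of $\p X$ containing $\p X'$ and $X\setminus X'$. With $d$ the Riemannian distance, define on $X'$
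\[
W(x)=\max\big\{\underline u(y)-e^{2t}d(x,y)^2+ct:\ y\in X,\ t_0\leq t\leq t_1\big\}.
\]
Where $W>ct_0$, the maximum is attained at some $t>t_0$. Differentiating in $t$ gives $P=e^{2t}d(x,y)^2\leq c/2$. As in \eqref{support}, we move $y$ by an affine map whose differential is an isometry $1+O(d(x,y))$. The Hessian of the penalty is then $O(P)$, because $d^2$ is smooth and vanishes to second order on the diagonal.

Apply this to the local smooth approximations of $\underline u$ and pass to the limit. If $c$ is small and $t_0$ is large, we find that on $\{W>ct_0\}$ the function $W$ is semiconvex and $\ddb W\in\mathcal K_{\delta/2}$ almost everywhere. Fix such $c$ and $t_0$.

As $t_1\to\infty$, the compact sets $\{W\leq ct_0+3\}$ decrease to a compact set $K\subset E_c$. Cover $K$ by the unit balls of finitely many charts $z^{(m)}$. In each chart, a large multiple of the function of Lemma \ref{lem-thin} gives $\phi_m$ with $-1/10\leq\phi_m\leq0$ and
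\[
\ddb\big(\phi_m-|z^{(m)}|^2/4\big)\in\mathcal K_\delta\quad\text{near }K\cap\{|z^{(m)}|\leq2\}.
\]
Let $\phi$ be a fine regularized maximum of the functions $\phi_m-|z^{(m)}|^2/4$, taken over the charts with $|z^{(m)}|<2$. Near $K$ it is smooth, $|\phi|\leq1/2$, and $\ddb\phi\in\mathcal K_\delta$.

For $t_1$ large we may therefore replace $W$ by $\max(W,\phi+ct_0+2)$ on $\{W<ct_0+3\}$. The result $W'$ is semiconvex, with $\ddb W'\in\mathcal K_{\delta/2}$ almost everywhere on $X'$.

On compact subsets of the collar, $W'-ct_1\to\underline u$ uniformly as $t_1\to\infty$. Let $\zeta$ be a cutoff equal to $0$ near $\p X'$ and to $1$ outside a compact subset of the collar. Fix $\eta>0$ small, and then take $t_1$ large. Use $W'-ct_1+\eta(\zeta-\frac12)$ where $\zeta=1$, its maximum with $\underline u$ on the rest of $X'$, and $\underline u$ outside $X'$. This defines a semiconvex function, equal to $\underline u$ near $\p X$, whose complex Hessian lies in $\mathcal K_{\delta/3}$ almost everywhere.

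The proof of Lemma \ref{lem-smooth} applies to the convex sets $\mathcal K_\eta$, with an arbitrarily small loss in $\eta$. Patching the local mollifications by Richberg's method \cite{Ri}, we obtain a smooth function $v$ with $v|_{\p X}=\varphi$ and $\ddb v\in\mathcal K_{\delta/4}$.

By \cite[Theorem 1.1]{CP}, the problem \eqref{dirichlet} has a smooth solution whenever the background form lies in $\Gamma_k$ and there is a smooth subsolution with the given boundary values. We apply this with background form $\chi+\ddb v$, boundary data $0$ and subsolution $0$. Adding $v$ to the solution proves Theorem \ref{thm-dirichlet}. \qed

\begin{thebibliography}{99}

\bibitem{AK} L. Ambrosio and B. Kirchheim, \emph{Currents in metric spaces}, Acta Math. 185 (2000), 1--80.

\bibitem{BT} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982), 1--40.

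\bibitem{Bl} Z. B\l ocki, \emph{Weak solutions to the complex Hessian equation}, Ann. Inst. Fourier 55 (2005), 1735--1756.

\bibitem{CKNS} L. Caffarelli, J. J. Kohn, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations II}, Comm. Pure Appl. Math. 38 (1985), 209--252.

\bibitem{CNX} G. Chen, S. Nie and Y. Xu, \emph{A numerical criterion for complex Hessian type equations on projective manifolds}, arXiv:2608.03815.

\bibitem{CM} J. Chu and N. McCleerey, \emph{Lelong numbers of $m$-subharmonic functions along submanifolds}, arXiv:2204.01963.

\bibitem{CP} T. C. Collins and S. Picard, \emph{The Dirichlet problem for the $k$-Hessian equation on a complex manifold}, Amer. J. Math. 144 (2022); arXiv:1909.00447.

\bibitem{De92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992), 361--409.

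\bibitem{DK} S. Dinew and S. Ko\l odziej, \emph{Non standard properties of $m$-subharmonic functions}, Dolomites Res. Notes Approx. 11 (2018).

\bibitem{EM} H. El Mir, \emph{Sur le prolongement des courants positifs ferm\'es}, Acta Math. 153 (1984), 1--45.

\bibitem{Fe} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{FS} J. E. Forn\ae ss and N. Sibony, \emph{Oka's inequality for currents and applications}, Math. Ann. 301 (1995), 399--419.

\bibitem{FLZZ} J. Fu, X. Li, D. Zhang and Z. Zhang, \emph{Nakai-Moishezon type criteria for Hessian type equations on compact K\"ahler manifolds}, arXiv:2609.40238.

\bibitem{Ga} L. G\aa rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. 8 (1959), 957--965.

\bibitem{GN} D. Gu and N. C. Nguyen, \emph{The Dirichlet problem for a complex Hessian equation on compact Hermitian manifolds with boundary}, arXiv:1604.08029.

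\bibitem{HL} F. R. Harvey and H. B. Lawson, \emph{Tangents to subsolutions: existence and uniqueness, Part I}, Ann. Fac. Sci. Toulouse Math. 27 (2018).

\bibitem{Ki} C. O. Kiselman, \emph{Attenuating the singularities of plurisubharmonic functions}, Ann. Polon. Math. 60 (1994), 173--197.

\bibitem{Mu} R. Murakami, \emph{Numerical criteria on the complex Hessian quotient equations with the Calabi symmetry}, arXiv:2412.03113.

\bibitem{PSWZ} K. Pang, H. Sun, Z. Wang and X. Zhou, \emph{Optimal integrability of $m$-subharmonic functions and complex Hessian equations}, arXiv:2612.11316.

\bibitem{Ri} R. Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. 175 (1968), 257--286.

\bibitem{Siu} Y.-T. Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. 27 (1974), 53--156.

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Fully non-linear elliptic equations on compact Hermitian manifolds}, J. Differential Geom. 109 (2018), 337--378.

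\bibitem{Xu} Y. Xu, \emph{Regularization and H\"older continuity for complex Hessian equations on Hermitian manifolds}, arXiv:2608.15552.

\end{thebibliography}

\end{document}
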